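# The finite-dimensional distributions of the Airy sheet

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give exact formulas for the law of the Airy sheet. On any finite grid, its distribution function at submodular thresholds is a convergent series of explicit contour integrals, and these values determine the law. At the four corners of a rectangle we obtain a Fredholm Pfaffian, and from it the two-point distribution. The proof identifies joint laws of last passage times with Hilbert series of varieties defined by rank conditions.

## 1. Introduction

### 1.1 Background

Nguyen and Remenik [NR] computed the law of the maximum of non-intersecting Brownian bridges in order to explain Johansson's identity [J]
$$\mathbb P\big(\sup_y\mathcal S(0,y)\le r\big)=F_{\rm GOE}(4^{1/3}r).$$
Here $\mathcal S$ is the Airy sheet, conjectured in [CQR] and constructed in [DOV]. The identity is the flat case of the variational formula $h(y)=\sup_x\,(h_0(x)+\mathcal S(x,y))$, through which $\mathcal S$ governs KPZ growth from all initial conditions at once.

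The following exact formulas for $\mathcal S$ were known.

* The slice $\mathcal S(0,\cdot)$ is the parabolic Airy$_2$ process [PS, J].
* Matetski, Quastel and Remenik [MQR] computed $\mathbb P(\mathcal S(x,y)\le f(x)+g(y)\text{ for all }x,y)$. They note in Remark 4.21 that this does not determine the joint law of the four values $\mathcal S(x_i,y_j)$, $i,j=1,2$. The multi-time formulas of [JR, L, LL] also concern a single initial condition.
* Shift invariance [BGW, D] reduces the joint law of $\mathcal S(x_i,y_i)$ to the Airy$_2$ process when the $x_i$ increase and the $y_i$ decrease, so that geodesics must cross.

Borodin, Gorin and Wheeler call the joint law of two general passage times "the simplest open question" [BGW, §1.1]. The descriptions of $\mathcal S$ in [DOV, DV, DS] are variational problems in the Airy line ensemble. To my knowledge, no formula was known even for the pair $\mathcal S(0,0),\mathcal S(1,1)$.

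### 1.2 Results

Fix $x_0>\dots>x_k$ and $y_0<\dots<y_l$. Give $P=\{0,\dots,k\}\times\{0,\dots,l\}$ the product order, with minimum $0$ and maximum $*$. For $p=(i,j)$ and $r\in\mathbb R^P$ put
$$S_p=\mathcal S(x_i,y_j),\qquad d_p=y_j-x_i,\qquad \varphi_p(t)=\tfrac13t^3+d_pt^2-r_pt,$$
and let $F(r)=\mathbb P(S_p\le r_p\text{ for all }p)$. Let $\mathcal K$ be the cone of *submodular* arrays, defined by
$$r_{i,j}+r_{i+1,j+1}\le r_{i+1,j}+r_{i,j+1}.$$
By crossing of paths, $S\in\mathcal K$ almost surely. The formula of [MQR] covers the subspace of dimension $k+l+1$ on which all these inequalities are equalities. The cone has full dimension $(k+1)(l+1)$.

Infinite contours run upwards, closed contours run counterclockwise, and each differential in a contour integral includes the factor $1/(2\pi \mathrm i)$.

**Four corners.** Let $k=l=1$. For each $p$ take vertical lines $Z_p$ just left of $-d_p$ and $W_p$ just right of it, with all eight lines distinct. On their union put $d\mu=e^{\varphi_p}dt$ on $W_p$ and $d\mu=e^{-\varphi_p}dt$ on $Z_p$. Define antisymmetric kernels $\mathsf A,\mathsf B$ to equal $1/(t-t')$ when $t,t'$ lie on the two lines of one of the following pairs, and to vanish otherwise:

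* for $\mathsf A$, every pair $\{W_p,Z_q\}$;
* for $\mathsf B$, the four pairs $\{W_p,Z_p\}$, and also $\{W_{10},W_{01}\}$ and $\{Z_{10},Z_{01}\}$.

Define
$$\mathcal P(r_{00},r_{10},r_{01},r_{11})=\sum_{m\ge0}\frac{(-1)^m}{(2m)!}\int \operatorname{Pf}[\mathsf A(t_i,t_j)]\,\operatorname{Pf}[\mathsf B(t_i,t_j)]\,d\mu^{\otimes 2m}.\tag{1}$$
This is the expansion of the Fredholm Pfaffian $\sqrt{\det(I+\mathsf{AB})}$.

**Theorem 1.** *The function $\mathcal P$ is entire, and $F=\mathcal P$ on $\mathcal K$.*

**Corollary 2 (two-point distribution).** *For $x_1<x_0$, $y_0<y_1$ and all real $a,b$,*
$$\mathbb P\big(\mathcal S(x_1,y_0)\le a,\ \mathcal S(x_0,y_1)\le b\big)=\int_{\mathbb R}(\partial_{r_{00}}\mathcal P)(s,a,b,a+b-s)\,ds .$$

**Arbitrary grids.** For vectors $w,z$ write
$$\Pi(w;z)=\prod_{i,j}(w_i-z_j),\qquad D(w)=\prod_{i\ne j}(w_i-w_j),\qquad \mathsf C(w;z)=\det\Big[\frac1{w_i-z_j}\Big].$$
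A function of one variable applied to a vector means the product over its entries. For functions $\omega=(\omega_p)_{p\in P}$ define the finite sum
$$\mathcal Z_n[\omega]=\sum_{(m_p)}\int\prod_{p<q}\chi_{pq}\ \prod_{p}\frac{(-1)^{m_p}}{m_p!^2}\,\mathsf C(w^p;z^p)^2\,\frac{\omega_p(w^p)}{\omega_p(z^p)}\,dz^p\,dw^p,\tag{2}$$
where
$$\chi_{pq}=\frac{\Pi(w^p;w^q)\,\Pi(z^p;z^q)}{\Pi(w^p;z^q)\,\Pi(z^p;w^q)} .$$
The vectors $z^p,w^p$ have length $m_p$, and the sum is over $0\le m_p\le n+\sum_{q>p}m_q$. The contours are disjoint and satisfy
$$z^p\prec w^p\ \text{ for all }p,\qquad w^q\prec z^p\ \text{ for }p<q,\tag{3}$$
where $\prec$ means "left of" or "inside".

For a large real $M$, put
$$\theta_p(t)=(1+d_p-d_0)t^2-(M+r_p-r_0)t .$$
Its critical point $c_p$ satisfies $0<c_q<c_p\le M/2$ for $p<q$. Use as contours the wedges $c+e^{\pm3\pi \mathrm i/4}\mathbb R_+$, with vertex $c<c_p$ for $z^p$ and $c>c_p$ for $w^p$, subject to (3). Take a wedge $\gamma_-$ left of all these, and a wedge $\gamma_+$ right of all these with vertex less than $M$. Given $u,v\in\mathbb C^n$, we can place their entries left of $\gamma_-$ by taking $M$ large. Set $H_0=1$ and
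$$H_n(u,v)=\frac{(-1)^n}{n!}\,e^{\sum(u_i^2-Mu_i-Mv_i)}\int_{(\gamma_+-\gamma_-)^n}\frac{D(V)\,e^{\sum(2MV_i-V_i^2)}}{\Pi(V;v)}\ \mathcal Z_n\Big[e^{\theta_p(t)}\frac{\Pi(t;u)}{\Pi(t;V)}\Big]dV.\tag{4}$$
Every integrand decays exponentially along its wedge.

Let $\Gamma$ consist of the rays $e^{\pm\pi \mathrm i/3}[1,\infty)$ and the segment joining their endpoints.

**Theorem 3 (the law of the Airy sheet).** *Let $k,l\ge0$.*

*(a) For $r\in\mathcal K$, the function $H_n$ is entire and does not depend on $M$ or on the wedges, and*
$$F(r)=\sum_{n\ge0}\frac{(-1)^n}{n!^2}\int_{(-\Gamma)^n}du\int_{\Gamma^n}dv\ \mathsf C(v;u)^2\,H_n(u,v)\prod_{i=1}^ne^{\varphi_0(v_i)-\varphi_0(u_i)}.\tag{5}$$
*The integrals converge absolutely, and the $n$-th term is $O(C^n/n!)$.*

*(b) The law of $(S_p)_{p\in P}$ is the only probability measure on $\mathcal K$ whose distribution function on $\mathcal K$ is (5).*

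For $k=l=0$ one has $H_n=1$, and (5) is the Tracy–Widom GUE distribution. Every finite subset of $\mathbb R^2$ lies in a grid, so Theorem 3 determines the law of $\mathcal S$. Formula (5) is not asserted outside $\mathcal K$. There $F$ is determined by (b), and Corollary 2 makes this explicit for two points.

### 1.3 Results used

Besides RSK, standard symmetric function theory and the Atiyah–Bott localization formula, we use five results.

**(I1)** [DOV, Theorem 1.3, rescaled.] Let $\sigma=N^{1/3}$. Take $N$ independent Brownian motions of variance $2$ and drift $-2\sigma$. The last passage time from time $x$ on the first line to time $\sigma/2+y$ on the last, minus $\sigma^2$, converges in law to $\mathcal S(x,y)$, jointly in $(x,y)$.

**(I2)** [DV, Theorem 1.7.] Let $G$ be the length of the longest chain of a unit Poisson process in $[2x\varepsilon^{-2},\varepsilon^{-3}+2y\varepsilon^{-2}]\times[0,\varepsilon^{-3}]$. Then $\varepsilon(G-2\varepsilon^{-3}-2(y-x)\varepsilon^{-2})$ converges in law to $\mathcal S(x,y)$, jointly in $(x,y)$.

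**(I3)** [St; Se, Theorem 2.1 and its corollaries.] In a generic matrix, take any sum of ideals, each generated by all minors of one size in an interval of columns. The sum is radical, and these minors form a Gröbner basis of it for a diagonal term order.

**(I4)** [R; Br, §2.] Schubert varieties in partial flag varieties are normal and have rational singularities.

**(I5)** [MV.] If $\lambda=(\alpha_1,\dots,\alpha_d\mid\beta_1,\dots,\beta_d)$ in Frobenius notation and $u,v\in\mathbb C^n$, the supersymmetric Schur function satisfies
$$\mathsf C(v;u)\,s_\lambda[u-v]=\pm\det\begin{pmatrix}\big((v_j-u_i)^{-1}\big)_{n\times n}&(u_i^{\alpha_j})_{n\times d}\\ (v_j^{\beta_i})_{d\times n}&0\end{pmatrix}.$$

Several other ideas come from the literature. The link between interval rank conditions and Schubert varieties is due to Knutson [K]. Our resolution is of the kind studied by Cibotaru [C]. Formula (11) is an operator form of the Borodin–Okounkov expansion [BO], in the spirit of [Mu].

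## 2. Passage times and rank conditions

We use plethystic notation. An alphabet is a formal sum of variables, $\bar X$ is the alphabet of reciprocals, and $\Omega[X]=\prod_{x\in X}(1-x)^{-1}$. Recall that
$$\Omega[X-Y]=\frac{\Omega[X]}{\Omega[Y]},\qquad \Omega[XY]=\sum_\lambda s_\lambda[X]s_\lambda[Y],\qquad s_\lambda[-X]=(-1)^{|\lambda|}s_{\lambda'}[X].$$

Consider arrays $(m_{ij})$ of nonnegative integers. The rows carry variables $A=(a_i)$. The columns form consecutive blocks labelled, from left to right,
$$(k,0),\dots,(1,0),(0,0),(0,1),\dots,(0,l).$$
The columns of block $p$ carry variables $B_p=(b_j)$. Put $B_p=0$ for the other $p\in P$, and $B_+=\sum_{p\neq0}B_p$.

Let $J_q$ be the union of the blocks $p\le q$, which is an interval. Let $G_q$ be the largest weight of an up-right path within the columns $J_q$.

Call $R\in\mathbb Z^P$ *admissible* if it is nonnegative, nondecreasing and submodular. For admissible $R$ define
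$$N_R[A;B]=\sum_{m:\ G_q\le R_q\ \forall q}\ \prod_{i,j}(a_ib_j)^{m_{ij}},\qquad h[A]=\frac{N_{R-R_0}[A;B]}{\Omega[AB_+]}.$$
The series $h$ does not involve $B_0$, because the threshold $0$ forces block $0$ to be empty.

Given alphabets $(X_p)_{p\in P}$, set $X_p=0$ outside $P$ and define
$$O_{i,j}=X_{i+1,j}+X_{i,j+1}-X_{i+1,j+1}\quad\text{for }(i,j)\ne *,\qquad O_*=A.\tag{6}$$
Equivalently, $X_p=A+\sum_{q\ge p}(X_q-O_q)$ for all $p$. Let $Q_\rho$ be the projection $s_\lambda\mapsto \mathbf 1_{\lambda_1\le\rho}\,s_\lambda$.

**Proposition 4.** *Let $R$ be admissible.*

*(a) Start from $\prod_p\Omega[B_pX_p]$. Run through $P$ in an increasing order, and at $p$ apply $Q_{R_p}$ in the alphabet $X_p$ and then substitute $X_p=O_p$. The result is $N_R$.*

*(b) With $V$ the eigenvalues of a Haar unitary matrix,*
$$\frac{N_R[A;B]}{\Omega[AB_+]}=\int_{U(R_0)}\Omega[-A\bar V-B_0V]\ h[A+V].\tag{7}$$

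*Proof.* Define $N'_R$ like $N_R$, but with $G_q$ replaced by the length of the longest chain of nonzero entries in $J_q$ that increases strictly in both coordinates. We first compute $N'_R$. It suffices to do this with $n>R_*$ rows and more than $n$ columns in each block. Let $c$ be the total number of columns.

**Step 1: a Hilbert series.** Let
$$\mathcal M=\{T\in\operatorname{Hom}(\mathbb C^c,\mathbb C^n):\ \operatorname{rank}T|_{J_q}\le R_q\text{ for all }q\}.$$
By (I3), the arrays counted by $N'_R$ are the exponents of the standard monomials of $\mathbb C[\mathcal M]$. So $N'_R$ is the torus character of $\mathbb C[\mathcal M]$.

**Step 2: singularities.** In $\mathbb C^c\oplus\mathbb C^n$, let $L_i(T)$ be the graph of $T|_{J_{i,l}}$ and let $E_j=\mathbb C^{J_{k,j}}\oplus0$. Then $L_i(T)\cap E_j=\ker T|_{J_{i,j}}$. Hence $T\in\mathcal M$ exactly when the flag $L(T)$ lies in
$$Y=\{L:\dim(L_i\cap E_j)\ge\delta_{ij}\text{ for all }i,j\},\qquad\delta_{ij}=|J_{i,j}|-R_{i,j}.$$

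Extend both flags by the zero space and the whole space, and extend the table $\delta$ accordingly. All its mixed second differences are nonnegative:

* in the interior, by submodularity;
* on the two lower sides, because the blocks are large;
* on the two upper sides, because $R$ is nondecreasing and $0\le R\le n$.

So $\delta$ is the table of a relative position of two flags. Therefore $Y$ is a Schubert variety, and equality holds on a dense open subset of it.

Let $\mathsf G$ be the stabilizer of the flag $E$. We claim that the map $(g,T)\mapsto gL(T)$ from $\mathsf G\times\operatorname{Hom}(\mathbb C^c,\mathbb C^n)$ to the flag variety is smooth. The Lie algebra of $\mathsf G$ contains all maps out of $\mathbb C^n$ and the upper triangular endomorphisms of $\mathbb C^c$. The lower triangular ones stabilize $L(0)$, and $T$ supplies the maps $\mathbb C^c\to\mathbb C^n$. So the differential is onto at $(1,0)$, and hence at $(1,T)$ for small $T$. Dilations of $\mathbb C^n$ belong to $\mathsf G$ and rescale $T$, so the claim follows by equivariance.

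The preimage of $Y$ is $\mathsf G\times\mathcal M$. By (I4), $\mathcal M$ is normal with rational singularities. Since smooth maps are open, the matrices with ranks exactly $R_q$ are dense in $\mathcal M$.

**Step 3: a resolution.** Let $\mathcal F$ be the variety of families of subspaces $V_p\subset\mathbb C^n$ with $\dim V_p=R_p$ and $V_p\subset V_q$ for $p\le q$. It is a tower of Grassmann bundles. First choose the flag along $(0,0),\dots,(k,0),\dots,(k,l)$. Then choose each remaining $V_{i,j}$ between $V_{i,j-1}$ and $V_{i+1,j}$, with $j$ increasing and $i$ decreasing.

Each of the latter steps has relative tangent class $\operatorname{Hom}(V_{i,j}-V_{i,j-1},V_{i+1,j}-V_{i,j})$. Adding these to the tangent class of the initial flag gives
$$T\mathcal F=\sum_p\operatorname{Hom}(V_p,O_p-V_p),$$
where $O_p$ is formed from the $V_q$ by (6) and $O_*=\mathbb C^n$.

The pairs $(V,T)$ with $T(\mathbb C^{J_p})\subset V_p$ for all $p$ form a vector bundle $\mathcal E$ over $\mathcal F$. The map $\mathcal E\to\mathcal M$ is proper, and it is an isomorphism over the dense set of exact ranks. By Step 2, the character of $\mathbb C[\mathcal M]$ is the equivariant Euler characteristic of $\mathcal O_{\mathcal E}$. Localization on $\mathcal F$ gives
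$$N'_R=\sum_{(V_p)}\ \prod_p\Omega[B_pV_p]\,\Omega[(O_p-V_p)\bar V_p],\tag{8}$$
where the $V_p$ are now nested subsets of $A$ of sizes $R_p$.

**Step 4: two ways to read (8).** Let $Q'_\rho$ project onto the Schur functions with at most $\rho$ rows. Let $O=O^+-O^-$ have distinct small entries, with $|O^+|-|O^-|\ge\rho$. Then
$$(Q'_\rho f)[O]=\int_{U(\rho)}f[V]\,\Omega[O\bar V]=\sum_{V\subset O^+,\ |V|=\rho}f[V]\,\Omega[(O-V)\bar V].\tag{9}$$
The first equality is orthogonality of characters. The second is the residue theorem. Indeed, the Haar density is $D(V)\prod V_i^{-\rho}/\rho!$, and the size condition removes its pole at $0$.

In (8), at a vertex with $i<k$ and $j<l$,
$$O_{i,j}=(V_{i+1,j}\cap V_{i,j+1})-\big(V_{i+1,j+1}\setminus(V_{i+1,j}\cup V_{i,j+1})\big).$$
The size condition here is exactly submodularity. At the other vertices it follows from monotonicity and $n>R_*$. Summing over the $V_p$ in increasing order and using (9) proves (a) for $N'$, with $Q'$ in place of $Q$. In particular, $N'_R$ is symmetric in each alphabet.

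Alternatively, fix $V=V_0$ in (8) and remove it from $A$ and from every $V_p$. Since $\sum_p(O_p-V_p)=A-V$, we get
$$N'_R[A]=\sum_{V\subset A,\ |V|=R_0}\Omega[(A-V)\bar V]\ \Omega[(B_0+B_+)V]\ N'_{R-R_0}[A-V].$$
Put $h'[A]=N'_{R-R_0}[A]/\Omega[AB_+]$. By (9),
$$\frac{N'_R}{\Omega[AB_+]}=\int_{U(R_0)}\Omega[A\bar V+B_0V]\,h'[A-V].\tag{10}$$

**Step 5: from strict chains to paths.** View an array as a multiset of points. Break ties in rows and columns to obtain a permutation $\pi$ whose positions are divided into blocks.

If ties are broken in increasing order, $G_q$ becomes the length of the longest increasing subsequence of $\pi$ in the blocks of $J_q$. Equal column labels are then allowed only at ascents of $\pi$, and equal row labels only at ascents of $\pi^{-1}$. If ties are broken in decreasing order, the same holds for strict chains, with descents in place of ascents.

So $N_R$ and $N'_R$ are sums, over the same permutations, of products of fundamental quasisymmetric functions with complementary descent sets. On symmetric functions, complementing descent sets is the involution $s_\lambda\mapsto s_{\lambda'}$. The degree in $A$ equals the total degree in $B$, so the signs cancel and
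$$N_R[A;B]=N'_R[-A;-B].$$
Negating all alphabets preserves (6), exchanges $Q'$ with $Q$, and turns (10) into (7). ∎

## 3. Contour integrals

**Lemma 5.** *Let $f$ be symmetric and holomorphic in $n$ variables, and let $\gamma$ wind once around the entries of $a$.*

*(a) The integral $\frac1{n!}\oint_{\gamma^n}\frac{D(\xi)}{\Pi(\xi;a)}f(\xi)\,d\xi$ equals $f(a)$ if $a$ has $n$ entries, and $0$ if it has fewer.*

*(b) Suppose $a$ has $n$ distinct entries and $\gamma_{\rm out}-\gamma_{\rm in}$ can be deformed to $\gamma$. Then*
$$\frac1{n!}\int_{\gamma_{\rm in}^n}\frac{D(\xi)f(\xi)}{\Pi(a;\xi)}\,d\xi=\sum_{m=0}^n\frac{(-1)^m}{m!^2}\int_{\gamma_{\rm out}^m}\!dw\oint dz\ \mathsf C(w;z)^2\,\frac{\Pi(w;a)}{\Pi(z;a)}\,f[a+w-z],$$
*where the $z$ integrals are residues at the entries of $a$.*

*Proof.* Part (a) is the residue theorem, since $D$ forces distinct residues.

For (b), let $\Delta$ be the Vandermonde product. By Cauchy's determinant and symmetry, we may replace $D(\xi)/(n!\,\Pi(a;\xi))$ by
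$$\frac{\Delta(\xi)}{\Delta(a)\prod_i(a_i-\xi_i)}.$$
Move each contour to $\gamma_{\rm out}$. Either $\xi_i$ becomes $a_i$, or it becomes a variable $w_i$. Let $I$ be the set of indices of the second kind and $m=|I|$. After symmetrizing in $w$, the factor multiplying $f[a+w-a_I]$ is
$$\frac{(-1)^m}{m!}\,\mathsf C(w;a_I)\,\frac{\Delta(w)\,\Pi(w;a_{I^c})}{\Delta(a_I)\,\Pi(a_I;a_{I^c})}.$$
By Cauchy's determinant, this is the sum of the $m!$ residues on the right at which $z$ is an ordering of $a_I$. ∎

We deduce that, for a symmetric function $f$, an integer $\rho\ge0$ and any difference $A$ of finite alphabets,
$$(Q_\rho f)[A]=\sum_{m\ge0}\frac{(-1)^m}{m!^2}\oint\!\!\oint \mathsf C(w;z)^2\,\frac{z^\rho}{w^\rho}\,\Omega[A(\bar z-\bar w)]\,f[A+w-z]\,dz\,dw,\tag{11}$$
on circles with $A\prec z\prec w$.

To see this for an ordinary alphabet $a$ of size $n$, apply Lemma 5(b) to $s_\lambda(\xi)\prod(a_i/\xi_i)^{\rho+n}$. The left side is $\mathbf 1_{\lambda_1\le\rho}s_\lambda(a)$, by the bialternant formula and
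$$\oint_{|\xi|<|a_i|}\frac{\xi^j\,(a_i/\xi)^{\rho+n}}{a_i-\xi}\,d\xi=a_i^j\,\mathbf 1_{j<\rho+n}.$$
Scaling $z$ and $w$ shows that each term of (11) is a symmetric function of $A$ of degree $|\lambda|$. Such a function is determined by its values on ordinary alphabets of size $|\lambda|$. So the terms with $m>|\lambda|$ vanish, and (11) holds for every $A$.

A *Poisson block of length $s$* is the specialization $\Omega[Bt]=e^{st}$. For positive $a_i$, it replaces the rows by independent Poisson processes of rates $a_i$ on an interval of length $s$. From now on all blocks other than $0$ are Poisson, and $\ell_p$ denotes their total length inside $J_p$.

**Proposition 6.** *Let $R$ be admissible. Let $A=a-a'$, where $a$ has $n$ entries and $a'$ has at most $n$. Let $B_0$ be a Poisson block plus a finite alphabet $b$. Put*
$$K=\frac{N_R}{\Omega[A(B_0+B_+)]},\qquad \omega_p(t)=t^{-R_p}\,e^{\ell_pt}\,\Omega[B_0t-A/t].$$
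*Use circles about $0$ that obey (3), enclose $a$ and $a'$, and exclude $\bar b$. Then*
$$K=\mathcal Z_n[\omega]=\sum_{m=0}^n\frac{(-1)^m}{m!^2}\oint\!\!\oint\mathsf C(w;z)^2\,h[z-w]\,\frac{\omega_0(w)}{\omega_0(z)}\,dz\,dw.\tag{12}$$
*If $a'$ and $b$ are empty and all $a_i>0$, then $K=\mathbb P(G_p\le R_p\ \forall p)$. In this case, with $g(t)=t^{-R_0-n}\,\Omega[B_0t]$ and $|\xi_j|<\min_i a_i$,*
$$K=\frac1{n!}\oint\frac{D(\xi)\,h[a-\xi]}{\Pi(a;\xi)}\,\frac{g(\xi)}{g(a)}\,d\xi,\qquad\text{and}\qquad\left|\frac{h[a-\xi]}{\Pi(a;\xi)}\right|\le\frac1{\Pi(a;|\xi|)}.\tag{13}$$

*Proof.* We work degree by degree in $B$. The resulting identities are finite sums of integrals over compact contours, so they can be summed over degrees.

Apply (11) at every vertex in Proposition 4(a), beginning with $*$. By (6),
$$X_p=A+\sum_{q\ge p}(w^q-z^q),\qquad O_p=A+\sum_{q>p}(w^q-z^q).$$
The factor $\Omega[O_p(\bar z^p-\bar w^p)]$ gives $\prod_{q>p}\chi_{pq}$ and the $A$-dependent part of $\omega_p$. The product $\prod\Omega[B_pX_p]$ gives the normalization and the $B$-dependent parts.

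Inside its contour, each entry of $z^p$ has only simple poles, at $a$ and at the $w^q$ with $q>p$. The residues must be distinct, so $m_p\le n+\sum_{q>p}m_q$. This proves $K=\mathcal Z_n[\omega]$. Taking $R_0=0$ and $B_0=0$ shows that $h[a-a']$ is entire in $(a,a')$.

Now let $a'$ be empty, and write $K\,\Omega[aB_0]=\sum_\lambda c_\lambda s_\lambda[B_0]$. By RSK on block $0$, only partitions $\lambda$ in the $n\times R_0$ rectangle occur. Let $\mu$ be the complement of $\lambda$ in that rectangle. For $V$ of size $R_0$,
$$(-1)^{|\lambda|}s_{\lambda'}(V)\,\Omega[-a\bar V]=a^{R_0}\,(-1)^{|\mu|}s_{\mu'}(\bar V)\,\Omega[-\bar aV].$$
Insert this in (7), use orthogonality, and substitute $V=-\xi$ plethystically. This gives
$$c_\lambda=a^{R_0}\cdot\big(\text{coefficient of }s_\mu[\xi]\text{ in }h[a-\xi]\,\Omega[\bar a\xi]\big).\tag{14}$$
Since $s_\lambda(\bar\xi)=\xi^{-R_0}s_\mu(\xi)$ in $n$ variables, orthogonality on $U(n)$ gives the integral in (13), for any $B_0$.

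Lemma 5(b) turns that integral into the last expression in (12). In each degree, every term of that expression is a symmetric function of $A$. So the identity extends to $A=a-a'$ as in the proof of (11). The terms with $m>n$ again vanish, because $z$ has poles only at $a$.

Finally let all $a_i>0$. Passage times across block $0$ between any two rows depend only on its RSK tableau in the row letters. Hence $c_\lambda/s_\lambda(a)$ is a conditional probability given the shape $\lambda$. Adding a constant to $R$ does not change $h$, so (14) applies to every $\mu$ with at most $n$ rows. Therefore
$$h[a-\xi]\,\Omega[\bar a\xi]=\sum_\mu\Psi_\mu\, s_\mu(\bar a)s_\mu(\xi),\qquad 0\le\Psi_\mu\le1 .$$
The bound in (13) follows from $|s_\mu(\xi)|\le s_\mu(|\xi|)$. ∎

## 4. The functions $H_n$

Fix $r\in\mathcal K$. Put $\ell_p=2\varepsilon^{-2}(d_p-d_0)$, and choose submodular integers
$$\rho_p=\ell_p+\varepsilon^{-1}(r_p-r_0)+O(1),\qquad\rho_0=0 .$$
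To do so, round the values on the two axes and the mixed second differences separately. For small $\varepsilon$ the array $\rho$ is admissible. Let $h^\varepsilon$ be the corresponding function $h$.

**Proposition 7.** *As $\varepsilon\to0$, $h^\varepsilon[e^{\varepsilon u}-e^{\varepsilon v}]\to H_n(u,v)$ locally uniformly on $\mathbb C^{2n}$.*

*Proof.* Put $\kappa=\lfloor M/\varepsilon\rfloor$, $R_p=\rho_p+\kappa+\lfloor2\varepsilon^{-2}\rfloor$, and
$$\Theta_p(t)=t^{-R_p}\,e^{(\ell_p+2\varepsilon^{-2})(t-1)} .$$
Then $\Theta_p(e^{\varepsilon\tau})\to e^{\theta_p(\tau)}$. We claim that, for small $\varepsilon$,
$$h^\varepsilon[a-\xi]=\frac{(-1)^n}{n!}\frac{\Theta_0(a)}{\xi^\kappa}\oint_{(\gamma_+-\gamma_-)^n}\frac{D(V)\,V^\kappa}{\Pi(V;\xi)\,\Theta_0(V)}\ \mathcal Z_n\Big[\Theta_p(t)\frac{\Pi(t;a)}{\Pi(t;V)}\Big]dV.\tag{15}$$
Here all contours are circles about $0$. The innermost is $\gamma_-$, which encloses $a$ and $\xi$, and the outermost is $\gamma_+$.

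If $j$ of the $V_i$ lie on $\gamma_+$, Proposition 6 applies with thresholds $R-j$. The inner $V_i$ form $a'$, and the outer ones form $\bar b$. So we may replace $\mathcal Z_n$ by the last expression in (12).

Its $m$-th term depends on $V$ through $\Pi(V;z)/\Pi(V;w)$. By Lemma 5(a), the $V$ integral vanishes for $m<n$ and sets $V=w$ for $m=n$. Since $\mathsf C(w;z)^2=D(w)D(z)/\Pi(w;z)^2$, the $z$ integral then sets $z=a$. The right side of (15) becomes
$$\frac{\xi^{-\kappa}}{n!}\oint\frac{D(w)}{\Pi(w;\xi)}\,w^\kappa\,h^\varepsilon[a-w]\,dw=h^\varepsilon[a-\xi].$$

Now take $a=e^{\varepsilon u}$ and $\xi=e^{\varepsilon v}$. Let $\Sigma=\{|\zeta e^{1-\zeta}|=1,\ |\zeta|\le1\}$ be the Szegő curve. It is a Lipschitz radial graph around $0$, and it leaves its corner at $1$ in the directions $e^{\pm3\pi \mathrm i/4}$. Deform each circle in (15) to $e^{\varepsilon c}\Sigma$, where $c$ is the vertex of the corresponding wedge in (4). In the coordinate $t=e^{\varepsilon\tau}$, this curve converges to that wedge. On it,
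$$c-\operatorname{Re}\tau\asymp|\tau-c|,\qquad\operatorname{Re}t=e^{\varepsilon c}\big(1+\varepsilon\operatorname{Re}(\tau-c)\big).$$

So $\log|\Theta_p|$ is affine in $\operatorname{Re}\tau$, with slope tending to $2(1+d_p-d_0)(c-c_p)$. For $V^\kappa/\Theta_0(V)$ the slope tends to $2(M-c)$. Thus the weight of every variable is $O(e^{-\delta|\tau|})$ for some $\delta>0$, uniformly in $\varepsilon$.

The rational part, including the differentials, is homogeneous of degree $0$. Every difference in a denominator has modulus at least a constant times $\varepsilon$. So this part is bounded by a fixed polynomial in the $|\tau|$'s. Dominated convergence gives (4). ∎

It follows that $H_n$ is entire and independent of all choices. It is symmetric in $u$ and in $v$, and it reduces to $H_{n-1}$ when $u_n=v_n$.

Each Taylor component of the power sum $\sum_i(e^{j\varepsilon u_i}-e^{j\varepsilon v_i})$ is a multiple of a power sum of the alphabet $u-v$. Also, evaluation at $u-v$ is injective on symmetric functions of degree at most $n$. Hence
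$$H_n(u,v)=\sum_\lambda\eta_\lambda\,s_\lambda[u-v],\tag{16}$$
summed by degree, with coefficients $\eta_\lambda$ independent of $n$.

**Lemma 8.** *There is a constant $C_0$ such that $|H_n(u,v)|\le\exp\big(C_0(n^2+\sum|u_i|^2+\sum|v_i|^2)\big)$ for all $n,u,v$.*

*Proof.* Constants below do not depend on $n,u,v$. In (4) take $M=M_1\sqrt n$ with $M_1$ large and fixed, and divide all variables, including $u$ and $v$, by $\sqrt n$. The rational part is unchanged, by homogeneity. The vertices of the wedges can now be chosen positive and independent of $n$.

Expand $(\gamma_+-\gamma_-)^n$ binomially. We obtain polynomially many integrals, each in $O(n)$ variables. Call the variables on one wedge a *family*, and number the families $s=1,2,\dots$ from left to right. The integrand has three properties.

* A family $t$ of size $m$ carries the factor $\Delta(t)^2/m!$, and the rest of the integrand is symmetric in $t$.
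* The other rational factors are differences between members of different families, or between a variable and an entry of $u$ or $v$. Their exponents lie in $[-2,2]$.
* The exponential weight of a variable $t$ is at most $e^{Cn(1+|t|^2)}$ everywhere, and at most $e^{Cn-\delta n|t|}$ on its wedge.

Let $\mathcal D_s(\varrho)$ be the union of the region left of the $s$-th wedge and the disc $|t|\le\varrho+s+M_1$. A variable integrated over $\partial\mathcal D_s(\varrho)$ is said to have *reach* $\varrho$. The reach of an entry of $u$ or $v$ is its modulus. By analytic continuation, (4) holds for arbitrary $u,v$ if all variables are given one sufficiently large reach.

We now shrink the contours, one family at a time from the left. For a family $t_1,\dots,t_m$, list the entries of $u,v$ and all variables of earlier families, each twice, in order of decreasing reach. Call this list $\nu_1,\nu_2,\dots$, and pad it with zeros of reach $0$.

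We have $\Delta(t)=\pm\det\big[\prod_{j<i}(t_{i'}-\nu_j)\big]_{i,i'}$. By antisymmetry of the remaining integrand, we may therefore replace one factor $\Delta(t)/m!$ by
$$\pm\prod_i\prod_{j<i}(t_i-\nu_j).$$
Every pole of $t_i$ inside its contour is now at some $\nu_j$ with $j\ge i$. So the reach of $t_i$ can be reduced to that of $\nu_i$. This step preserves the symmetry in later families.

The sum of the squared reaches in a family is at most twice the corresponding sum over $u$, $v$ and the earlier families. The number of families is fixed, so
$$\sum\varrho^2\le C\sum(|u_i|^2+|v_i|^2).$$
All remaining denominators are bounded below. So the rational part is at most $C^{n^2}\prod(1+|t|)^{Cn}$, with the product over all variables and all entries of $u,v$. Integrating a variable of reach $\varrho$ then contributes at most $e^{Cn(1+\varrho^2)}$.

The total, including the prefactor in (4), is at most $\exp\big(Cn(n+\sum|u_i|^2+\sum|v_i|^2)\big)$. Undoing the scaling proves the lemma. ∎

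The factor $e^{C_0n^2}$ is too large to sum (5) directly. We remove it by using the fact that the coefficients in (16) do not depend on $n$.

**Lemma 9.** *There is a constant $L$ with the following property. Let $\mu_1,\mu_2$ be positive measures on $\mathbb C$ whose supports are at distance at least $1$, with $\int e^{L|t|^2}d\mu_i\le E$. Then*
$$\frac1{n!^2}\int|\mathsf C(v;u)^2H_n(u,v)|\,d\mu_1^{\otimes n}(u)\,d\mu_2^{\otimes n}(v)\le C\,\frac{(4eE^2)^n}{n!},$$
*where $C$ does not depend on $n$ or on the measures.*

*Proof.* Let $\lambda=(\alpha_1,\dots,\alpha_d\mid\beta_1,\dots,\beta_d)$. Take the torus on which $|u_i|$ is the even integer in $(\sqrt{\alpha_i},\sqrt{\alpha_i}+2]$ and $|v_i|$ is the odd integer in $(\sqrt{\beta_i},\sqrt{\beta_i}+2]$. We claim that
$$\eta_\lambda=\pm\oint\mathsf C(v;u)\,H_d(u,v)\prod_{i=1}^d u_i^{-\alpha_i-1}v_i^{-\beta_i-1}\,du\,dv .$$
Insert (16) and (I5), and consider the Frobenius rank of each partition.

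* A partition of rank greater than $d$ gives a zero determinant.
* For rank less than $d$, each term of the determinant has a factor $(v_j-u_i)^{-1}$ whose two variables occur nowhere else in it. This factor integrates to zero, by homogeneity.
* For rank $d$, the determinant is a product of two alternants, and only $\lambda$ survives.

This proves the claim. On the torus $|\mathsf C|\le d!$. Since $d^2\le|\lambda|=\sum(\alpha_i+\beta_i+1)$, Lemma 8 gives
$$|\eta_\lambda|\le C_1^{|\lambda|}\prod_i(\alpha_i!\,\beta_i!)^{-1/2}.\tag{17}$$

For general $n$, expand the determinant in (I5) along its last $d$ rows and columns. There are at most $4^n d!^2$ terms. By Hadamard's inequality, $\mathsf C(v;u)$ and all its minors have modulus at most $n^{n/2}$. Also $\int|t|^\alpha d\mu_i\le E\sqrt{\alpha!}\,L^{-\alpha/2}$.

Combine these bounds with (17), and absorb $d!^2$ into $C_2^{|\lambda|}$ for some $C_2\ge1$. The integral is at most
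$$(4E^2n)^n\sum_\lambda\prod_{i=1}^{d(\lambda)}C_2\,\big(C_2/\sqrt L\big)^{\alpha_i+\beta_i}.$$
The $\alpha_i$ are distinct, and so are the $\beta_i$. For $L=4C_2^2$ the sum is therefore at most $\prod_{j\ge0}(1+C_22^{-j})^2<\infty$. Finally, $n^n\le e^nn!$. ∎

## 5. Proof of Theorem 3(a)

Let $\sigma=N^{1/3}$ be large and put $T=\sigma/2+d_0$. Take $N$ Brownian motions of variance $2$ and drifts $2u_i$. For $p=(i,j)$, let $\mathcal L_p$ be their last passage time from $x_i$ to $\sigma/2+y_j$.

Apply (13) with $a=e^{\varepsilon u}$, with $B_0$ a Poisson block of length $2T\varepsilon^{-2}$, and with
$$R_p=\rho_p+\lfloor2T\varepsilon^{-2}+(\sigma^2+r_0)/\varepsilon\rfloor .$$
The centred and rescaled Poisson processes converge to the Brownian motions. Passage times are continuous functionals, and each $\mathcal L_p$ has a continuous law. So $K$ converges to $F_N:=\mathbb P(\mathcal L_p\le\sigma^2+r_p\ \forall p)$.

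Put $\xi=e^{\varepsilon v}$ with $\operatorname{Re}v_j=c<\min u_i$. The ratio $g(\xi)/g(a)$ has Gaussian decay in $\operatorname{Im}v$, uniformly in $\varepsilon$. By the bound in (13), the other factors grow at most polynomially. Proposition 7 and dominated convergence give
$$F_N=\frac1{N!}\int_{(c+\mathrm i\mathbb R)^N}\frac{D(v)\,H_N(u,v)}{\Pi(u;v)}\,\frac{g_N(v)}{g_N(u)}\,dv,\qquad g_N(t)=e^{Tt^2-(\sigma^2+r_0)t}.$$

When $T>2C_0$, Lemma 8 allows us to move the contours to $\Gamma$. Apply Lemma 5(b), use the reduction of $H_N$ to $H_n$, and let every $u_i\to-\sigma$. We obtain
$$F_N=\sum_{n=0}^N\frac{(-1)^n}{n!^2}\oint dz\int_{\Gamma^n}dw\ \mathsf C(w;z)^2\,H_n(z,w)\,\frac{\psi_N(w)}{\psi_N(z)}.\tag{18}$$
The $z$ contour surrounds $-\sigma$, and
$$\psi_N(t)=e^{f_N(t)+d_0t^2-r_0t},\qquad f_N(t)=\sigma^3\log(1+t/\sigma)+\tfrac12\sigma t^2-\sigma^2t .$$

We have $f_N'(t)=\sigma t^2/(\sigma+t)$, so $\psi_N\to e^{\varphi_0}$. For the $z$ contour, follow $-\Gamma$ out to $|t|=\sigma$ and close it along the long arc of $|t+\sigma|=\sigma$. Integrating $f_N'$ along the rays, and computing directly on the arc, gives:

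* $\operatorname{Re}f_N\le-\delta\min(|t|^3,\sigma|t|^2)$ on the rays of $\Gamma$, for an absolute constant $\delta>0$;
* $\operatorname{Re}f_N\ge|t|^3/6$ on the rays of $-\Gamma$ with $|t|\le\sigma$;
* $\operatorname{Re}f_N=|t|^4/(4\sigma)\ge|t|^3/4$ on the arc.

So for large $N$, the measures $|\psi_N|^{\pm1}|dt|$ on the two contours satisfy the hypothesis of Lemma 9 with one value of $E$. By dominated convergence, (18) tends to the right side of (5), whose terms obey the stated bound. By (I1) and continuity of the Tracy–Widom law, $F_N\to F(r)$. ∎

## 6. Proof of Theorem 3(b)

We prove a local statement by induction on $k$.

*Let $\nu$ be a finite signed measure carried by $\mathcal K$, and let $U\subset\mathbb R^P$ be open. If $\nu(S\le r)=0$ for all $r\in\mathcal K\cap U$, then $\nu$ vanishes on $U$.*

For $k=0$ the cone is the whole space, and the statement follows by taking differences over boxes.

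For $k\ge1$, write $S=(S',S_k)$, where $S_k$ is the last row. Then $S\in\mathcal K$ exactly when $S'$ is submodular and the vector $S_k-S_{k-1}$ is nonincreasing. It suffices to show that $\nu$ vanishes near the centre of a cube $U'\times U''\subset U$ centred at a point of $\mathcal K$.

Fix a rational vector $g\in U''$. Apply the induction hypothesis to the measure $\nu(dS',S_k\le g)$ on the open set
$$\{S'\in U':\ g-S_{k-1}\text{ is strictly decreasing}\}.$$
It vanishes there.

Disintegrate $\nu$ into signed measures $\nu^{S'}$ over the $S'$-marginal of $|\nu|$. For almost every $S'\in U'$, we have $\nu^{S'}(S_k\le g)=0$ for all rational $g\in U''$ with $g-S_{k-1}$ strictly decreasing. By right continuity, this holds for all $g\in U''$ with $g-S_{k-1}$ nonincreasing.

For a general $g$, replace $g-S_{k-1}$ by its running minimum. This does not change the event $\{S_k\le g\}$ on $\mathcal K$. The new $g$ still lies in $U''$ if $(S',g)$ is close to the centre. So the distribution function of $\nu^{S'}$ vanishes on a full neighbourhood, and hence $\nu$ vanishes near the centre.

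Applying the statement to the difference of two probability measures proves (b). ∎

## 7. Proofs of Theorem 1 and Corollary 2

*Proof of Theorem 1.* Both Pfaffians in (1) are bipartite. Their product vanishes unless $W_p$ and $Z_p$ carry the same number $m_p$ of points for each $p$. In that case, order the points in pairs $(w^p_i,z^p_i)$. Cauchy's determinant gives
$$\operatorname{Pf}\mathsf A=\prod_p\mathsf C(w^p;z^p)\prod_{\{p,q\}}\chi_{pq},\qquad \operatorname{Pf}\mathsf B=\chi_{10,01}^{-1}\prod_p\mathsf C(w^p;z^p),$$
where $\{p,q\}$ runs over all six pairs of distinct vertices. For the second formula, note that the block of $\mathsf B$ belonging to $10$ and $01$ has Pfaffian
$$(-1)^{m_{01}}\,\mathsf C(w^{10},z^{01};z^{10},w^{01}).$$

The only incomparable pair is $\{10,01\}$. So $\operatorname{Pf}\mathsf A\operatorname{Pf}\mathsf B$ is the rational integrand of (2). Counting assignments of points to contours shows that (2), summed over all $(m_p)$, is a series of the form (1).

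If the kernels are bounded and the measure has bounded total variation, Hadamard's inequality bounds the $m$-th term of such a series by
$$C^mm^m/(2m)!.\tag{19}$$
The measure $\mu$ has Gaussian decay, locally uniformly in complex $r$. So $\mathcal P$ is entire.

Now let $r\in\mathcal K$, and choose admissible thresholds
$$R_p=2\varepsilon^{-3}+2d_p\varepsilon^{-2}+r_p\varepsilon^{-1}+O(1).$$
Apply Proposition 6 with $n$ rows of rate $\varepsilon^{-3}/n$, and with Poisson blocks for which $J_p$ has length $s_p=\varepsilon^{-3}+2d_p\varepsilon^{-2}$. Let $n\to\infty$, using (19). The probability that $G_p\le R_p$ for all $p$ in the model of (I2) is then the series (1) on circles, with $e^{\varphi_p}$ replaced by
$$\omega_p(t)=t^{-R_p}\exp\big(s_p(t-1)-\varepsilon^{-3}(t^{-1}-1)\big).$$

Put $t=e^{\varepsilon\tau}$, with $\tau=c+\mathrm i\vartheta$ on the lines $W_p,Z_p$ and $|\vartheta|\le\pi/\varepsilon$. Then $\omega_p(t)\to e^{\varphi_p(\tau)}$, and
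$$\log\frac{|\omega_p(t)|}{\omega_p(|t|)}=-\big(2(c+d_p)+o(1)\big)\frac{1-\cos\varepsilon\vartheta}{\varepsilon^2}.$$
This gives uniform Gaussian decay of $\omega_p$ on $W_p$ and of $1/\omega_p$ on $Z_p$. The rescaled kernels $\varepsilon/(t-t')$ are bounded and converge to $1/(\tau-\tau')$. By (19), the series converges to $\mathcal P(r)$. By (I2), the probability converges to $F(r)$. ∎

*Proof of Corollary 2.* For $\delta>0$ put
$$\pi_s=\mathcal P(s,a,b,a+b-s)-\mathcal P(s-\delta,a,b,a+b-s).$$
Both arguments lie in $\mathcal K$. By Theorem 1 and the inequality $S_{11}\le S_{10}+S_{01}-S_{00}$,
$$\mathbb P(s-\delta<S_{00}\le s,\ S_{10}\le a-\delta,\ S_{01}\le b)\ \le\ \pi_s\ \le\ \mathbb P(s-\delta<S_{00}\le s,\ S_{10}\le a,\ S_{01}\le b).$$
Sum over a partition of $(-m,m]$ into intervals of length $\delta$, and let $\delta\to0$. Since $S_{10}$ has no atoms and $\mathcal P$ is smooth,
$$\mathbb P(-m<S_{00}\le m,\ S_{10}\le a,\ S_{01}\le b)=\int_{-m}^m(\partial_{r_{00}}\mathcal P)(s,a,b,a+b-s)\,ds.$$
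The same bounds show that the integrand is nonnegative. Let $m\to\infty$. ∎
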